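\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\Mb}{\overline M}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\sgn}{sgn}

\title[The optimal stable range for nonorientable surfaces]{The optimal stable range for mapping class groups of nonorientable surfaces away from two}
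\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, once $2$ is inverted, the homology of the mapping class groups of nonorientable surfaces is stable in a range of slope $\frac23$ in the genus, and that this range is optimal. As a corollary, we find the exact genus in which the nonorientable Miller--Morita--Mumford monomials of a given degree become independent.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $N_{g,r}$ be the compact nonorientable surface with $g\geq1$ crosscaps and $r$ boundary circles. The \emph{mapping class group} $\Gamma(S)$ of a compact surface $S$ consists of the isotopy classes of diffeomorphisms that are the identity on $\partial S$. We put $N\Gamma_{g,r}=\Gamma(N_{g,r})$, and write $\Gamma_{g,r}$ for the corresponding group of an oriented surface of genus $g$.

In the oriented case the stable range is well understood. Harer's stability theorem \cite{Har85} was sharpened by Ivanov \cite{Iva89}, Boldsen \cite{Bol12} and Randal-Williams \cite{RW16}. Galatius, Kupers and Randal-Williams \cite[Theorem B]{GKRW19} showed that $H_d(\Gamma_{g,1},\Gamma_{g-1,1};\Z)$ vanishes for $3d<2g$ and is nonzero for $3d=2g$.

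In the nonorientable case, boundary sum with the M\"obius strip $N_{1,1}$ defines the \emph{crosscap stabilization map} $N\Gamma_{g-1,r}\to N\Gamma_{g,r}$. Wahl \cite{Wah08} proved stability for this map with slope $\frac14$ and identified the stable homology. Randal-Williams \cite[\S1.4]{RW16} raised the slope to $\frac13$, and Vistrup \cite{Vis21} proved secondary stability theorems, also of slope $\frac13$. We know of no larger range in the literature, even with rational coefficients.

If surfaces are compared by their Euler characteristic, then $\frac13$ corresponds exactly to the optimal oriented slope. We show that, away from $2$, the true range is twice as large.

\begin{maintheorem}\label{thm:A}
Let $g\geq2$ and $r\geq1$. Then
\[
H_d(N\Gamma_{g,r},N\Gamma_{g-1,r};\Z[\tfrac12])=0\qquad\text{for }3d<2(g-1).
\]
This is optimal: for all $i\geq1$ we have $H_{4i}(N\Gamma_{6i+1,r},N\Gamma_{6i,r};\Q)\neq0$.
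\end{maintheorem}

The number $g-1$ is the genus of the orientation double cover of $N_{g,0}$. So the range is Harer's optimal range for that cover. It is necessary to invert $2$, since for example $H_2(N\Gamma_{7,1},N\Gamma_{6,1};\Z)\neq0$ \cite[\S4]{Vis21}, and we prove nothing new at that prime.

Let $\zeta_i\in H^{4i}(N\Gamma_{g,r};\Q)$ be the transfer of $p_1^i$, where $p_1$ is the Pontryagin class of the vertical tangent bundle of the universal surface bundle. Wahl \cite{Wah08} showed that the stable homology with $\Z[\frac12]$-coefficients is that of $Q_0(BO(2)_+)$, and that the stable rational cohomology is $\Q[\zeta_1,\zeta_2,\dots]$.

\begin{maincorollary}\label{cor:B}
Let $g\geq3$ and $r\geq0$.
\begin{enumerate}
\item If $3d\leq2g-4$, then $H_d(N\Gamma_{g,r};\Z[\frac12])\cong H_d(Q_0(BO(2)_+);\Z[\frac12])$, and $\Q[\zeta_1,\zeta_2,\dots]\to H^*(N\Gamma_{g,r};\Q)$ is an isomorphism in degree $d$.
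\item The monomials of degree $4i$ in the $\zeta_j$ are linearly independent in $H^{4i}(N\Gamma_{g,r};\Q)$ if and only if $g\geq6i+1$.
\end{enumerate}
\end{maincorollary}

For $r=0$ this describes the moduli space of real curves of genus $h=g-1$ without real points: its rational cohomology is polynomial on the $\zeta_j$ in degrees $d\leq\frac{2h-2}{3}$.

\begin{table}[ht]
\begin{tabular}{l|cccccccc}
$d$&2&3&4&5&6&7&8&12\\\hline
\cite{RW16}&9&12&15&18&21&24&27&39\\
Theorem \ref{thm:A}&5&7&8&10&11&13&14&20
\end{tabular}
\medskip
\caption{The genus from which each result shows that $H_d(N\Gamma_{g,1};\Z[\frac12])$ is stable.}
\end{table}

\subsection{The twisted stabilization maps}

Our induction needs twisted coefficients. Throughout, $\Bbbk=\Z[\frac12]$. For a surface $S$ with orientation double cover $\widetilde S$, put
\[
E(S)=H_1(\widetilde S;\Bbbk).
\]
Diffeomorphisms and embeddings lift canonically to $\widetilde S$, so these modules are compatible with stabilization. The deck transformation splits $E(S)$ into eigenspaces $E^+\oplus E^-$, and $E^+\cong H_1(S;\Bbbk)$.

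\begin{maintheorem}\label{thm:C}
Let $g\geq2$ and $n\geq0$. If $3d+n<2(g-1)$, then
\[
H_d\bigl(N\Gamma_{g,1},N\Gamma_{g-1,1};E(N_{g,1})^{\otimes n},E(N_{g-1,1})^{\otimes n}\bigr)=0.
\]
\end{maintheorem}

The dependence on $n$ is also optimal; see Remark \ref{rem:n}.

\subsection{Organization of the paper}

We start, as Harer \cite{Har85} did, from a complex of nonseparating arcs on which the mapping class group has many orbits. Its connectivity, due to Wahl, has slope $1$. The difficulty is that cutting along $p$ arcs can create up to $p-1$ new boundary circles, each of which costs one more unit of genus. Most of our work goes into cancelling this loss.

\begin{enumerate}
\item In Section \ref{sec:roses} we map the arc complex to a complex of \emph{rose systems}, whose simplices have more symmetry.
\item In Section \ref{sec:holes} we show that homology which really depends on a boundary circle starts in a higher degree.
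\item In Section \ref{sec:filtration} we partition the orbits of simplices into cubes, in the manner of a shelling. The homology of each cube really depends on almost all the new boundary circles.
\item In Section \ref{sec:small} we treat the exceptional orbits. Inverting $2$ matters here: we kill homology with symmetries that act by a sign, a device familiar from \cite{HV98}.
\item In Section \ref{sec:proofs} we prove the main results. Optimality comes from Morita's relations among the $\kappa$-classes \cite{Mor03}.
\end{enumerate}

\section{The complex of rose systems}\label{sec:roses}

Write $\oplus$ for boundary sum. Let $g\geq2$, $S^-=N_{g-1,1}$ and $S=S^-\oplus N_{1,1}=N_{g,1}$.

\subsection{Chord diagrams}

A \emph{chord diagram} is a finite set of chords of a circle, with distinct endpoints, up to homeomorphism of the circle. Its \emph{intersection graph} has the chords as vertices, two being adjacent when they cross. We call a diagram \emph{connected}, or a \emph{tree}, if its graph is. A connected diagram that is not a tree is \emph{cyclic}. A chord is \emph{pendant} if it crosses exactly one other chord. Each of the paths $P_1,P_2,P_3$ on one, two and three vertices, the star $K_{1,3}$ and the triangle $K_3$ is the graph of exactly one diagram, which we denote by the same symbol.

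A \emph{type} is a nonempty finite disjoint union of connected diagrams, each on its own circle. After deleting a chord from a type, we put the resulting components on separate circles. The group $\Aut(\delta)$ of a type $\delta$ consists of the permutations of the endpoints that preserve the chords and are induced by homeomorphisms of the circles. The character $\sgn$ is the sign of the induced permutation of the chords, and we call automorphisms even or odd accordingly.

Fill each circle of $\delta$ with a disc and attach a twisted band for each chord. This gives a surface $\Sigma(\delta)$, whose boundary circles are the \emph{faces} of $\delta$. Its mod $2$ intersection matrix is the identity plus the adjacency matrix of the intersection graph. Let $\nu(\delta)$ be the nullity of this matrix over $\F_2$, so that a connected diagram has $\nu+1$ faces. With $p(\delta)$ the number of chords, define the \emph{level} and the \emph{excess} of $\delta$ by
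\[
k(\delta)=p(\delta)+\nu(\delta),\qquad e(\delta)=p(\delta)-2\nu(\delta).
\]
Both are additive over components. Deleting a chord raises $\nu$ by at most one, so it never raises the level.

The next estimate is of a kind known in graph theory, where $\nu$ is called the parity dimension \cite{ASZ02}.

\begin{lemma}\label{lem:trees}
We have $e(P_1)=1$, $e(P_2)=0$ and $e(K_{1,3})=2$. Every other tree has $e\geq3$.
\end{lemma}

\begin{proof}
The kernel is defined by the equations $x_u=\sum_{u'\sim u}x_{u'}$, which give the first two values. In a tree with at least three vertices, either two leaves have the same neighbour, or some leaf $u$ has a neighbour $v$ with exactly one other neighbour $w$.

In the first case, deleting both leaves preserves $\nu$ and leaves a tree of excess $e-2$. In the second, the equations at $u,v,w$ say that $x_u=x_v$ and $x_w=0$, and determine $x_v$. So deleting $u,v,w$ preserves $\nu$ and leaves a possibly empty forest of excess $e-3$. By induction $e\geq3$, unless we are in the first case and the smaller tree is $P_2$. Then the tree is $K_{1,3}$ and $e=2$.
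\end{proof}

\begin{lemma}\label{lem:sym}
\begin{enumerate}
\item The group $\Aut(P_2)$ is the group of signed permutations of the basis $a,b$ of $H_1(\Sigma(P_2))$ given by the bands. The two faces have classes $a\pm b$. For each face $x$ there is an odd involution $\rho_x$ that preserves both faces and reverses the orientation of $x$ only.
\item Each face of $K_3$ is preserved, with its orientation, by an odd automorphism. There is an even automorphism that preserves all three faces and reverses each of them.
\item The types $P_1\sqcup P_1$ and $K_{1,3}$ have odd automorphisms.
\end{enumerate}
\end{lemma}

\begin{proof}
Realize $\Sigma(P_2)$ and $\Sigma(K_3)$ as neighbourhoods of two and three equally spaced lines through the origin in $\mathbb{RP}^2$. The automorphisms are the dihedral symmetries, and each face surrounds a point at infinity. The reflection in a line $\ell$ through the origin reverses local orientations along $\ell$, and preserves them at the point at infinity perpendicular to $\ell$. The rotation by $\pi$ reverses them along the whole line at infinity. This gives (1) and (2). For (3), exchange the two components, or the outer two of the three parallel chords.
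\end{proof}

\subsection{Rose systems and their stabilizers}

A \emph{rose} in $S$ is a graph with one vertex, embedded in the interior, whose loops, or \emph{petals}, are all one-sided. A small circle around the vertex carries a chord diagram $\delta$, and a regular neighbourhood of the rose is $\Sigma(\delta)$. If $\delta$ is disconnected, we can \emph{split} the rose by pulling its vertex apart into one vertex for each component of $\delta$. The result is well defined up to isotopy, because a noncrossing partition of points on a circle is realized by disjoint subdiscs in only one way up to isotopy.

\begin{definition}
A \emph{rose system} is a nonempty finite disjoint union of roses with connected diagrams whose complement in $S$ is connected and nonorientable. The cell complex $\cR(S)$ has one $(p-1)$-simplex for each isotopy class of rose systems with $p$ petals. Faces of a simplex are obtained by deleting petals and splitting.
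\end{definition}

The petals of a rose system are independent in $H_1(S;\F_2)$, since the complement is connected. In particular each simplex has distinct vertices.

A simplex $\sigma$ has a type $\delta$, a regular neighbourhood $\Sigma_\sigma\cong\Sigma(\delta)$ and a complementary subsurface $T_\sigma$. An Euler characteristic count shows that $T_\sigma$ has genus $g-k(\delta)$. We call the faces of $\delta$ the \emph{holes} of $T_\sigma$. A hole that comes from a component $P_1$ bounds a M\"obius strip, so its Dehn twist is trivial in $\Gamma(S)$. We regard such a hole as a marked point with a local orientation, which $\Gamma(T_\sigma)$ is required to preserve.

\begin{lemma}\label{lem:stab}
A type occurs in $\cR(S)$ if and only if its level is at most $g-1$. Every isomorphism between the types of two simplices is induced by an element of $\Gamma(S)$. The stabilizer $G_\sigma$ of a simplex of type $\delta$ is an extension
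\[
1\to\Gamma(T_\sigma)\to G_\sigma\to\Aut(\delta)\to1.
\]
\end{lemma}

\begin{proof}
The first two statements follow from the classification of surfaces, because the holes of a connected nonorientable surface can be permuted and reversed at will.

The petals are pairwise nonisotopic, and none is isotopic to its reverse since $\pi_1(S)$ is free. So $G_\sigma\to\Aut(\delta)$ is well defined. An element of its kernel can be isotoped to be the identity on $\Sigma_\sigma$, and so comes from $\Gamma(T_\sigma)$. Finally, no component of $\Sigma_\sigma$ is a disc or an annulus. For such a subsurface, the only mapping classes of the complement that become trivial in $S$ are products of twists about boundaries of M\"obius strips \cite{Stu09}, and we have divided these out.
\end{proof}

\subsection{Consequences for relative homology}

The groups, modules and complexes that we attach to $S$ have counterparts for $S^-$. For a group $G$ and a module or chain complex $M$ with counterparts $G^-$ and $M^-$, we write
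\[
\HH_*(G;M)=H_*\bigl(\operatorname{Cone}(C_*(G^-;M^-)\to C_*(G;M))\bigr).
\]
Representatives of orbits of simplices are chosen in $S^-$ whenever possible. The simplices of level $g-1$, whose complements have genus one, have no counterpart. For them, and for all surfaces of genus one, we take $M^-=0$. Theorem \ref{thm:C} is then the statement
\begin{equation}\tag{$\mathrm S_g$}
\HH_d\bigl(N\Gamma_{g,1};E(N_{g,1})^{\otimes n}\bigr)=0\quad\text{whenever }3d+n<2(g-1),
\end{equation}
and $(\mathrm S_1)$ is trivially true.

\begin{proposition}\label{prop:onto}
For $V=E(S)^{\otimes n}$ and $d\leq g-2$, the augmentation induces a surjection
\[
\HH_d(\Gamma(S);C_*\cR(S)\otimes V)\to\HH_d(\Gamma(S);V).
\]
\end{proposition}

\begin{proof}
Choose a basepoint in $\partial S\cap\partial S^-$. Let $\cA(S)$ be the complex of systems of one-sided loops at this point, disjoint elsewhere, with connected nonorientable complement. The cone of $C_*\cA(S)\to\Bbbk$ has homology only in degrees $\geq g-1$, by Theorem \ref{thm:wahl}. For $S^-$ the bound is $g-2$. So the statement holds with $\cA$ in place of $\cR$. Pushing the basepoint into the interior and splitting gives an equivariant map $\cA(S)\to\cR(S)$, compatible with stabilization, and the surjection factors through it.
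\end{proof}

We never need to know the connectivity of $\cR(S)$ itself.

\section{Surfaces with holes}\label{sec:holes}

Let $T$ be a nonorientable surface of genus $h$ with a distinguished boundary circle $\partial_0$ and finitely many holes. A hole is either another boundary circle or a marked point with a local orientation. Stabilization takes place along $\partial_0$. For a set $A$ of holes, let $T_A$ be obtained by filling in the holes not in $A$, and put $\widehat T=T_\emptyset\cong N_{h,1}$. Fix $m\geq0$ and write
\[
F=E(\widehat T)^{\otimes m},\qquad M_t(A)=\HH_t(\Gamma(T_A);F),\qquad M_t=\HH_t(\Gamma(T);F).
\]
A \emph{symmetry} is a diffeomorphism that fixes $\partial_0$ but may permute and reverse holes. It should be supported in $T^-$ if $h\geq2$. Symmetries act on $M_t$.

\subsection{Filling in holes}

Filling in holes gives maps $M_t(A)\to M_t(A')$ for $A'\subset A$. Let $\Mb_t(A)\subset M_t(A)$ be the intersection of their kernels over all $A'\subsetneq A$. This is the usual cross-effect construction.

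\begin{lemma}\label{lem:cross}
\begin{enumerate}
\item The group $\Mb_*(A)$ is the homology of the total homotopy fibre of the cube of chain complexes underlying $A'\mapsto M_*(A')$, $A'\subset A$.
\item Filter $M_t$ by the submodules $\bigcap_{|A|<j}\ker(M_t\to M_t(A))$. The quotients are $\bigoplus_{|A|=j}\Mb_t(A)$, equivariantly for symmetries.
\item A symmetry that preserves each hole in $A$, with its orientation, acts trivially on $\Mb_t(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Adding a hole $x$ next to $\partial_0$ gives a section of $M_t(A)\to M_t(A-x)$ that commutes with filling in the other holes. So the cube splits, one direction at a time, which gives (1) and (2). A symmetry as in (3) acts on $\Gamma(T_A)$ and $F$ as an inner automorphism.
\end{proof}

\begin{lemma}\label{lem:gain}
Assume $(\mathrm S_h)$. Then
\[
\Mb_t(A)=0\quad\text{if }3t+m<2(h-1)+\tfrac32|A|.
\]
If $|A|=2$ and $3t+m=2(h-1)+3$, then a symmetry that preserves both holes and reverses both orientations acts on $\Mb_t(A)$ by $-1$.
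\end{lemma}

\begin{proof}
We induct on $|A|$, for all $m$ at once. The case $A=\emptyset$ is $(\mathrm S_h)$. Choose $x\in A$. For $A'\subset A-x$ there is a Birman exact sequence
\[
1\to\pi_1(\Phi_{A'})\to\Gamma(T_{A'\cup x})\to\Gamma(T_{A'})\to1.
\]
Here $\Phi_{A'}$ is the orientation cover of $T_{A'}$, with marked points removed, if $x$ is a marked point. If $x$ is a boundary circle, it is the frame bundle, which is a trivial circle bundle over that cover. It is connected and aspherical, and its reduced homology lies in degrees $j=1,2$.

Each $H_j(\Phi_{A'})$ has a filtration, natural in $A'$, whose quotients are among $\Bbbk$, $E(\widehat T)$ and modules $U_y$ for $y\in A-x$. Here $U_y$ is the trivial module $\Bbbk^2$ spanned by the two lifts of $y$ if $y\in A'$, and is zero otherwise.

The Hochschild--Serre filtration is natural on chains, so it applies to the total fibre in Lemma \ref{lem:cross}(1). Its bottom row cancels in the $x$-direction. Hence $\Mb_t(A)$ is built from subquotients of the following groups, with $j\geq1$:
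\begin{itemize}
\item $\Mb_{t-j}(A-x)$, with coefficients $F$ or $F\otimes E(\widehat T)$;
\item for each $y$, the homology in degree $t-j$ of the total fibre of the cube indexed by the sets $A'\subset A-x$ that contain $y$, tensored with $\Bbbk^2$. Before tensoring, this is an extension of $\Mb_{t-j}(A-x-y)$ by $\Mb_{t-j}(A-x)$, with coefficients $F$.
\end{itemize}
In the first case $3t+m$ drops by at least $2$ and one hole is lost. In the second it drops by at least $3$ and at most two holes are lost. This completes the induction.

In the borderline case with $A=\{x,y\}$, only $M_{t-1}(\emptyset)\otimes U_y$ remains. Since the symmetry reverses $x$, it acts on the orientation cover by its canonical lift followed by the deck transformation. Give the two lifts of $y$ their boundary orientations. The canonical lift exchanges them and preserves these orientations. The deck transformation exchanges them and reverses the orientations. So the action on $U_y$ is $-1$, while the action on $M_{t-1}(\emptyset)$ is trivial.
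\end{proof}

\subsection{Tethers}

Order the holes of $T$. Let $D$ be a set of holes, and suppose given disjoint arcs, the \emph{tethers}, one from each $x\in D$ to a later hole. They should lie in $T^-$ if $h\geq2$. For $J\subset D$, let $T^J\subset T$ be obtained by cutting along the tethers of the holes in $J$. This surface still has genus $h$. The inclusions give a cube of chain complexes computing $\HH_*(\Gamma(T^J);F)$, which we call the \emph{tether cube}.

\begin{lemma}\label{lem:tether}
The degree $t$ homology of the total homotopy cofibre of the tether cube is a quotient of $M_t$. It has a filtration with quotients $\Mb_t(A)$ for $A\supset D$.
\end{lemma}

\begin{proof}
The tethers in $J$ form a forest on the set of holes, and its components are the holes of $T^J$. We name each component after its latest element, which is its only element outside $J$.

Consider $T^J\subset T^{J'}$ for $J'\subset J$, and let $\pi$ be the map from the holes of $T^{J'}$ to those of $T^J$. The composite $T^J\subset T^{J'}\subset(T^{J'})_A$ factors through $(T^J)_{\pi(A)}$. The last inclusion $(T^J)_{\pi(A)}\subset(T^{J'})_A$ is isotopic to a diffeomorphism if $\pi$ is injective on $A$. Hence the maps of the cube preserve the filtrations of Lemma \ref{lem:cross}(2). On the quotients, the component $\Mb_t(B)\to\Mb_t(A)$ is an isomorphism if $\pi$ maps $A$ bijectively to $B$, and is zero otherwise.

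Number the holes in order. As $\pi(x)\geq x$, we may filter further by the sum of the elements of $A$, and then only the components with $A=B$ remain. The cube of homology groups becomes a sum over $A$ of cubes that are $\Mb_t(A)$ when $J\cap A=\emptyset$, with isomorphisms between these, and zero otherwise. The total complex of such a cube is acyclic unless $A\supset D$. In that case it is concentrated at $J=\emptyset$. The spectral sequence of the total cofibre therefore collapses and gives the result.
\end{proof}

\subsection{The contribution of a simplex}

From here until the end of Section \ref{sec:small}, we assume $(\mathrm S_h)$ for all $h<g$. We fix $V=E(S)^{\otimes n}$, and $d$ denotes any integer with
\[
w:=2(g-1)-3d-n\geq1.
\]

Let $\sigma$ be a simplex of type $\delta$, and write $\Sigma=\Sigma_\sigma$ and $T=T_\sigma$. Let $W\subset E(S)$ be the image of $E(T)$, and let $U\subset W$ be spanned by the lifts of the holes. The surface $\widetilde T$ is connected and contains $\partial\widetilde S$. So the exact sequences of $(\widetilde S,\widetilde T)$ and $(\widetilde S,\widetilde\Sigma)$ give
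\[
U\cong\operatorname{im}\bigl(H_1(\partial\widetilde\Sigma)\to H_1(\widetilde\Sigma)\bigr),\qquad
W/U\cong E(\widehat T),\qquad
E(S)/W\cong H_1(\widetilde\Sigma,\partial\widetilde\Sigma).
\]
We call $U$ and $E(S)/W$ the \emph{local factors}. They are free $\Bbbk$-modules and are the same for $S^-$ as for $S$. They split over the components of $\Sigma$, and $G_\sigma$ acts on them through $\Aut(\delta)$.

Give $U$, $W/U$ and $E(S)/W$ the \emph{weights} $-1$, $0$ and $1$. This defines a $G_\sigma$-invariant increasing filtration of $V$. Its quotients are direct sums of modules
\begin{equation}\label{eq:pieces}
E(\widehat T)^{\otimes(n-s)}\otimes\Lambda,
\end{equation}
where $\Lambda$ is a tensor product of $s$ local factors.

Put $t=d-p(\delta)+1$, $h=g-k(\delta)$ and $m=n-s$. Then
\[
3t+m=2(h-1)+3-w-e(\delta)-s.
\]
So Lemma \ref{lem:gain} gives the basic estimate: for all $t'\leq t$,
\begin{equation}\label{eq:basic}
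\Mb_{t'}(A)=0\quad\text{if}\quad e(\delta)+s+\tfrac32|A|>3-w.
\end{equation}
The right-hand side of this inequality is at most $2$.

By Shapiro's lemma, the orbit of $\sigma$ contributes $\HH_t(G_\sigma;V\otimes\sgn)$ in total degree $d$. By Lemmas \ref{lem:stab} and \ref{lem:cross}, this group is built from subquotients of the \emph{terms}
\begin{equation}\label{eq:terms}
H_j\bigl(\Aut(\delta)_A;\Mb_{t-j}(A)\otimes\Lambda\otimes\sgn\bigr),
\end{equation}
where $\Aut(\delta)_A$ is the stabilizer of $A$. Such a term vanishes if $e(\delta)+s+\frac32|A|+3j>2$.

\section{A filtration of the complex of rose systems}\label{sec:filtration}

The excess of a cyclic diagram can be very negative, so \eqref{eq:basic} is not enough for single orbits. In this section we group the orbits into tether cubes.

\subsection{Layers}

A chord is \emph{short} if one of the two arcs between its endpoints contains exactly one other endpoint. The \emph{skeleton} of a cyclic diagram is obtained by deleting short chords one after another until none is left. Two short chords of a cyclic diagram cannot cross, so deleting one leaves the other short. Hence the result does not depend on the order. The skeleton of a type is obtained by replacing each cyclic component by its skeleton and keeping the trees unchanged. The skeleton of a simplex is the corresponding face.

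We will use the following observation twice. Let $c$ be a pendant chord of a cyclic diagram $\delta$. In a sequence of deletions of short chords, no chord is ever short around an endpoint of $c$, for these two chords would then form a whole component. Therefore:
\begin{equation}\label{eq:skip}
\text{\emph{any such sequence for $\delta$ gives one for $\delta-c$ by omitting $c$.}}
\end{equation}

Order types lexicographically by the triple
\[
\bigl(k,\ \#\{\text{crossing pairs}\}-p,\ \#\{\text{chords of the skeleton}\}\bigr).
\]

\begin{lemma}\label{lem:layers}
This order defines an invariant filtration of $\cR(S)$ by subcomplexes, starting with the set of vertices. Each quotient of cellular chains is a direct sum of complexes induced from $G_\kappa$-complexes $Q(\kappa,k)$. Here $Q(\kappa,k)$ is spanned by the simplices of level $k$ whose skeleton is the simplex $\kappa$. Its differential only deletes pendant chords that are not in $\kappa$.
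\end{lemma}

\begin{proof}
Delete a chord $c$. The level does not rise. If it is unchanged, then $\nu$ rises, so $c$ crosses some chord. If $c$ crosses at least two, the second entry drops. If $c$ is pendant, the second entry is unchanged. In that case the skeleton shrinks if it contains $c$ and is unchanged otherwise, by \eqref{eq:skip}.
\end{proof}

We call $Q(\kappa,k)$ a \emph{layer}. If all components of $\kappa$ are trees, a nonzero layer consists of $\kappa$ alone.

\subsection{Capping faces}

Fix a skeleton $\kappa$. On each of its cyclic components, choose an orientation of the circle and a gap between consecutive endpoints. A diagram with this skeleton arises by repeatedly inserting short chords. Its endpoints therefore form consecutive blocks, one around each endpoint of $\kappa$. Cut the circle between the two blocks next to the chosen gap. Each cyclic component becomes a \emph{word} in which every chord occurs twice, first \emph{opening} and then \emph{closing}. We study one such component.

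Call the intervals between consecutive letters \emph{corners}. Since the bands are twisted, the faces are traced out as follows. Each chord joins the two corners immediately to the left of its letters, and it joins the two corners immediately to their right. The \emph{root} is the face containing the cut.

Any other face has a rightmost corner. Both letters adjacent to this corner are closing, since an opening letter joins each adjacent corner to one further right. If the letter on the right belongs to $v$, we say that the face \emph{closes at $v$}. The next corner then belongs to the root or to a face that closes later. Whether a face closes at $v$ depends only on the word up to the closing letter of $v$.

A \emph{cap at $v$} is a chord $c$ that occurs in the pattern $c\,v\,c$, where the middle letter is closing. If a face closes at $v$, we can \emph{cap} that face by inserting a cap at $v$. The new band merges the face with that of the next corner. So the level is unchanged, and so are the chords at which the other faces close. We call a cap \emph{removable} if it arises in this way. A word is \emph{reduced} if it has no removable cap.

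\begin{lemma}\label{lem:partition}
Every word is obtained from a unique reduced word $\beta$ by capping a set $J$ of faces of $\beta$ other than the root. Every such set $J$ occurs.
\end{lemma}

\begin{proof}
Let $\delta^+$ be obtained from $\delta$ by capping a face that closes at $v$. It suffices to show that the removable caps of $\delta^+$ are the new cap and those of $\delta$.

Let $c'$ be a cap at $v'$ that is either removable in $\delta$, or is an old chord forming a cap in $\delta^+$. Then $v\notin\{c',v'\}$. In the first case this is because no face closes at $c'$ or $v'$, and in the second it is clear from the patterns. So $c'$ is a cap in both words.

If $v'$ closes before $v$, the removability of $c'$ in either word is decided by the same initial segment. If $v'$ closes after $v$, then a face closes at $v$ in $\delta-c'$, and capping it does not affect whether a face closes at $v'$.
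\end{proof}

For a word $\delta$, let $\delta^\circ$ be obtained by deleting caps, removable or not, until none is left. This is well defined for the same reason as the skeleton. We compare reduced words $\beta$ first by the number of chords of $\beta^\circ$. If these agree, we compare their sequences of openings and closings lexicographically, with closing smaller than opening.

\begin{lemma}\label{lem:order}
Let $\delta$ have reduced word $\beta$. Let $c$ be a chord of $\beta$, not in the skeleton, that is pendant in $\delta$. Then the reduced word $\beta'$ of $\delta-c$ is strictly smaller than $\beta$.
\end{lemma}

\begin{proof}
We have $\beta^\circ=\delta^\circ$ and $(\beta')^\circ=(\delta-c)^\circ$. By \eqref{eq:skip}, the latter has at most as many chords as $\delta^\circ$, and fewer if $c$ lies in $\delta^\circ$. So assume that it does not.

When $\delta$ is rebuilt from $\delta^\circ$, the chord $c$ is inserted as a cap at some chord $v$. Later insertions can only put opening letters between the opening of $c$ and the closing of $v$. Hence
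\[
\delta=X\,c\,Y\,v\cdots,\qquad\delta-c=X\,Y\,v\cdots,
\]
where $c$ and all letters of $Y$ are opening and $v$ is closing.

The two words have the same removable caps lying inside $X$. Let $\overline X$ be the result of deleting them. The word $\delta$ has no removable cap at $v$. Indeed, $c$ is not one, and after deleting the last letter of a nonempty $Y$ the letter before $v$ is still opening. So $\beta$ begins with $\overline X\,c\,Y\,v$.

For $\beta'$ there are three possibilities.
\begin{itemize}
\item It begins with $\overline X\,Y\,v$.
\item The last letter of $Y$ has become a removable cap and is deleted as well.
\item The word $Y$ is empty and $v$ has itself become a removable cap. Then the opening of $v$, which is followed by a closing letter, is deleted from $\overline X$.
\end{itemize}
In each case, at the first place where the sequences differ, $\beta'$ has a closing letter and $\beta$ an opening one.
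\end{proof}

Call a type with skeleton $\kappa$ \emph{reduced} if all its cyclic components are. Let $\nu_c$ denote the sum of the nullities of the cyclic components.

\begin{proposition}\label{prop:cubes}
As a complex of $\Gamma(T_\kappa)$-modules, $Q(\kappa,k)$ has a finite filtration whose quotients $Q_\beta$ are indexed by the reduced types $\beta$ of level $k$ with skeleton $\kappa$. For any coefficients $F$, the group
\[
\HH_d(\Gamma(T_\kappa);Q_\beta\otimes F)
\]
is the homology in degree $d-p(\beta)+1$ of the total cofibre of a tether cube in $T_\beta$, with coefficients $F$ and with $\nu_c(\beta)$ tethers. If $k=k(\kappa)$, the filtration can be chosen to begin with $Q_\kappa$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:stab}, the $\Gamma(T_\kappa)$-orbits of simplices in the layer correspond to the tuples of words with skeleton $\kappa$ and level $k$. An automorphism that is trivial on the skeleton is trivial, so the stabilizer of $\sigma$ in $\Gamma(T_\kappa)$ is $\Gamma(T_\sigma)$.

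Group the orbits by their reduced types. A chord deleted by the differential is either a removable cap, or is as in Lemma \ref{lem:order}. So any linear extension of the product order on reduced types gives a filtration, and in the quotient $Q_\beta$ only removable caps are deleted. The simplices with reduced type $\kappa$ form a subcomplex, so they can be listed first.

Choose a simplex in which all $\nu_c(\beta)$ available faces of $\beta$ are capped. Its faces containing $\beta$ represent the orbits in $Q_\beta$, by Lemma \ref{lem:partition}. Order the holes of $T_\beta$ by where they close, putting the roots and the faces of trees last. The caps meet $T_\beta$ in disjoint arcs, each joining a hole to a later one, and capping the set $J$ gives the complement $T_\beta^J$. Shapiro's lemma finishes the proof.
\end{proof}

\section{Low-dimensional calculations}\label{sec:small}

We now estimate every layer. Recall that $3d+n<2(g-1)$.

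\subsection{Layers with a cyclic component}

\begin{proposition}\label{prop:cyclic}
If $\kappa$ has a cyclic component, then $\HH_d(G_\kappa;Q(\kappa,k)\otimes V)=0$.
\end{proposition}

\begin{proof}
Write $Q=Q(\kappa,k)$. For a reduced type $\beta$, put $\epsilon(\beta)=e(\beta)+\frac32\nu_c(\beta)$. Filter $V$ with respect to a simplex of type $\beta$. By Proposition \ref{prop:cubes}, Lemma \ref{lem:tether} and \eqref{eq:basic}, a quotient \eqref{eq:pieces} contributes nothing to the homology of $Q_\beta$ in degree $d$ if
\begin{equation}\label{eq:eps}
\epsilon(\beta)+s>3-w.
\end{equation}

A cyclic component with $p$ chords has $\nu\leq p-1$, so it adds $p-\frac\nu2\geq\frac{p+1}2$ to $\epsilon$. A tree adds its excess. By Lemma \ref{lem:trees}, we have $\epsilon(\beta)>2$ unless $\beta$ consists of one $K_3$ and some copies of $P_2$, in which case $\epsilon(\beta)=2$.

If this exception does not occur in the layer, then $\HH_*(\Gamma(T_\kappa);Q\otimes V)$ vanishes in degrees $\leq d$. The Hochschild--Serre spectral sequence then gives the claim for $G_\kappa$.

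It remains to treat the case where $\kappa$ is the exceptional type and $k=k(\kappa)$. All simplices $\sigma$ of $Q$ then have $\widehat T_\sigma\cong\widehat T_\kappa$. So we may filter $V$ once, $G_\kappa$-equivariantly, with respect to $\kappa$. The quotients with $s\geq1$ satisfy \eqref{eq:eps} for all $\beta$.

Consider the remaining quotient $F=E(\widehat T_\kappa)^{\otimes n}$. By \eqref{eq:eps}, the group $\HH_d(\Gamma(T_\kappa);Q\otimes F)$ vanishes if $w\geq2$. If $w=1$, only $Q_\kappa$ contributes to it. By Lemma \ref{lem:tether} it is then a quotient of the contribution $M_t\otimes\sgn$ of the simplex $\kappa$, which spans a $G_\kappa$-invariant subcomplex of $Q$. Since all lower degrees vanish, $\HH_d(G_\kappa;Q\otimes F)$ is a quotient of the coinvariants $(M_t\otimes\sgn)_{\Aut(\kappa)}$.

We show that these vanish, using Lemma \ref{lem:cross}(2). As $e(\kappa)=-1$, we have $\Mb_t(A)=0$ for $|A|\geq3$. Suppose that $A$ contains at most one face of $K_3$. Then Lemma \ref{lem:sym}(2) gives an odd automorphism that acts trivially on $\Mb_t(A)$. Otherwise $A$ consists of two faces of $K_3$, and we are in the borderline case of Lemma \ref{lem:gain}. Then the even automorphism of Lemma \ref{lem:sym}(2) acts by $-1$. Either way, some element acts by $-1$ on $\Mb_t(A)\otimes\sgn$, and $2$ is invertible.
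\end{proof}

\subsection{Forests}

Let $\delta$ be a type all of whose components are trees, $q$ of them equal to $P_2$. The involutions $\rho_x$ of Lemma \ref{lem:sym}(1) generate a normal subgroup $(\Z/2)^{2q}$ of $\Aut(\delta)$ that preserves every hole.

For a component $P_2$, the surface $\widetilde\Sigma$ is a sphere with four boundary circles. Its homology $U$ has rank three, and the intersection pairing identifies the other local factor with the dual of $U$. The eigenspace $U^+$ has basis $a,b$, or equally the classes of the two faces. The line $U^-$ is fixed by both involutions. Hence each local factor is a sum of characters of $(\Z/2)^{2q}$, each nontrivial on at most one $\rho_x$.

If $x\notin A$, then $\rho_x$ acts by $-1$ on $\Mb(A)\otimes\sgn$. Therefore
\begin{equation}\label{eq:twist}
\text{\emph{a term \eqref{eq:terms} vanishes unless $|A|+s\geq2q$.}}
\end{equation}

\begin{proposition}\label{prop:forest}
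If $\delta$ is a union of trees, and is neither $P_1$ nor $P_2$, then its orbit contributes zero in degree $d$.
\end{proposition}

\begin{proof}
By \eqref{eq:twist}, all terms vanish if $e(\delta)+2q\geq3$. By Lemma \ref{lem:trees}, this leaves $P_1\sqcup P_1$ and $K_{1,3}$. Both have excess $2$, so only the term with $s=j=0$ and $A=\emptyset$ can be nonzero. An odd automorphism acts on its coefficients by $-1$.
\end{proof}

\subsection{Two crossing petals}

The types $P_2$ and $P_3$ both have level $3$. Their layers are consecutive, and we treat them together.

\begin{proposition}\label{prop:P2}
The subquotient of $C_*\cR(S)$ spanned by the simplices of types $P_2$ and $P_3$ has vanishing $\HH_d(\Gamma(S);-\otimes V)$.
\end{proposition}

\begin{proof}
Choose a rose of type $P_3$ with petals $a,b,c$, where $b$ crosses $a$ and $c$. Its neighbourhood $\Sigma'$ is a copy of $N_{3,1}$, and we may write $S=\Sigma'\oplus S'$, with stabilization taking place in $S'$. In the subquotient, its boundary is $[a,b]+[b,c]$. Put
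\[
t=d-1,\qquad H=\HH_t(G_{[a,b]};V\otimes\sgn).
\]
By Proposition \ref{prop:forest}, it suffices to show that the differential from the orbit of $[a,b,c]$ maps onto $H$.

Filter $V$ by weight with respect to $[a,b]$. As $e(P_2)=0$, by \eqref{eq:twist} the only possibly nonzero terms have $A=\emptyset$, $s=2$ and $j=0$. They are the groups
\[
Y\otimes(\Lambda\otimes\sgn)_{\Aut(P_2)},\qquad Y=\HH_t(\Gamma(S');E(S')^{\otimes(n-2)}),
\]
one for each choice of two tensor positions and two local factors.

Only $U^+=\langle a,b\rangle$ and its dual $(E/W)^-=\langle a^*,b^*\rangle$ contribute to these coinvariants. Changes of sign kill the tensors that involve both letters, and exchanging $a$ and $b$ identifies the others up to sign. So the coinvariants are generated by
\[
a\otimes a\ \text{ in weight $-2$},\qquad a\otimes a^*,\ a^*\otimes a\ \text{ in weight $0$},\qquad a^*\otimes a^*\ \text{ in weight $2$}.
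\]

The group $\Gamma(S')$ fixes $L=E(\Sigma')\subset E(S)$. So $y\in Y$ and $v\in L\otimes L$, inserted at the chosen positions, define a class $y\cdot v$ for the stabilizer of any face of $[a,b,c]$. Its leading term is $y$ tensored with the leading term of $v$.

Let $\alpha\in L$ generate the line $U^-$ belonging to $[b,c]$. It pairs trivially with $b$ and $c$. It pairs to a unit with $a$, because $a$ crosses each hole of $[b,c]$ once. After rescaling, its leading term with respect to $[a,b]$ is $a^*$.

Let $\tau$ be the Dehn twist about the hole of $[a,b]$ with class $a+b$. It lies in $G_{[a,b]}$, is supported in $\Sigma'$ and commutes with $\Gamma(S')$. Hence $y\cdot(\tau-1)v=0$ in $H$. We have
\[
\tau a=a,\qquad\tau c=c\pm(a+b),\qquad\tau\alpha-\alpha\in U^-.
\]
So $(\tau-1)(c\otimes a)$ has weight $-2$, and its image in the coinvariants is $\pm a\otimes a$. Likewise $(\tau-1)(c\otimes\alpha)$ has weight $0$ and image $\pm a\otimes a^*$. The same holds with the factors exchanged. Going up the filtration, we conclude that every class coming from coefficients of weight less than $2$ is zero in $H$. It follows that $H$ is spanned by the classes $y\cdot(\alpha\otimes\alpha)$.

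Now place $y\cdot(\alpha\otimes\alpha)$ on $[a,b,c]$. Its boundary is the sum of the corresponding classes on $[a,b]$ and $[b,c]$. With respect to $[b,c]$, the tensor $\alpha\otimes\alpha$ has weight $-2$. So the second class vanishes, by what we have just proved applied to $[b,c]$. Thus every generator of $H$ is a boundary.
\end{proof}

\subsection{One petal}

\begin{proposition}\label{prop:P1}
For a vertex $\sigma$, the map $\HH_d(G_\sigma;V)\to\HH_d(\Gamma(S);V)$ is zero.
\end{proposition}

\begin{proof}
Write $S=S''\oplus N_{1,1}\oplus N_{1,1}$, so that $S^-$ consists of the first two summands. Let $u$ be the crosscap transposition, the half twist exchanging the last two summands. Put $S'=u^{-1}(S^-)$. This subsurface contains $S''$ and misses the middle crosscap, whose core we take as $\sigma$.

As $e(P_1)=1$, a nonzero term has $A=\emptyset$ and $s\leq1$. Reversing $\sigma$ acts by $-1$ on both local factors, so $s=0$. Hence
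\[
\HH_d(\Gamma(S');E(S')^{\otimes n})\to\HH_d(G_\sigma;V)
\]
is onto, where the source is taken relative to $S''$. Let $y$ be a class in the source. Its boundary $z\in H_{d-1}(\Gamma(S'');E(S'')^{\otimes n})$ maps to zero in the homology of $\Gamma(S')$.

A mapping class $\phi$ supported outside $S''$ commutes with $\Gamma(S'')$ and fixes $E(S'')$. It therefore defines a cross product $\phi\times z\in H_d(\Gamma(S);V)$, which is additive in $\phi$. Conjugation by $u$ carries the chains of $\Gamma(S')$ into those of $\Gamma(S^-)$. It is chain homotopic to the identity, by a homotopy that restricts on $\Gamma(S'')$ to the cross product with $u$. So the image of $y$ in $\HH_d(\Gamma(S);V)$ is that of $\pm u\times z$. This step is standard in stability proofs; compare \cite{Wah13}.

The element $u^2$ is the twist about the boundary of the last two summands. Twists about boundaries of M\"obius strips are trivial, so the lantern relation gives
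\[
\pm2\,u\times z=t_{\partial S}\times z-t_{\partial S'}\times z+t_{\partial S''}\times z-t_{\partial S^-}\times z.
\]
The first two twists commute with $\Gamma(S')$ and fix $E(S')$, so their products with $z$ vanish. The last two products come from $\Gamma(S^-)$, so they vanish in the relative group. Since $2$ is invertible, $y$ maps to zero.
\end{proof}

\section{The stable range and its optimality}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We prove $(\mathrm S_g)$ by induction, starting from the trivial case $g=1$. Let $g\geq2$ and $3d+n<2(g-1)$, so that $d\leq g-2$. Consider
\[
\HH_d(G_\sigma;V)\to\HH_d(\Gamma(S);C_*\cR(S)\otimes V)\to\HH_d(\Gamma(S);V),
\]
where $\sigma$ is a vertex. The first map is onto by Lemma \ref{lem:layers} and Propositions \ref{prop:cyclic}, \ref{prop:forest} and \ref{prop:P2}. The second is onto by Proposition \ref{prop:onto}. The composite is zero by Proposition \ref{prop:P1}. So the last group vanishes.
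\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A} and Corollary \ref{cor:B}]
The vanishing in Theorem \ref{thm:A} follows from $(\mathrm S_g)$ and Lemmas \ref{lem:cross} and \ref{lem:gain}, with $m=0$. So for $r\geq1$, the map
\begin{equation}\label{eq:limit}
H_d(N\Gamma_{g,r};\Bbbk)\to\operatorname*{colim}_{g'}H_d(N\Gamma_{g',r};\Bbbk)
\end{equation}
is onto for $3d\leq2g-1$ and bijective for $3d\leq2g-4$. By \cite[Theorems A and B and their corollaries]{Wah08}, the target does not depend on $r$ and is as described in the introduction. This proves Corollary \ref{cor:B}(1) for $r\geq1$.

For $r=0$ we use the resolution by embedded discs \cite[\S11]{RW16}. It gives a spectral sequence
\[
E^1_{j,t}=H_t(N\Gamma_{g,j+1};\Bbbk)\Rightarrow H_{j+t}(N\Gamma_{g,0};\Bbbk),
\]
whose face maps fill in holes. For $3t\leq2g-4$, putting all the holes in a single disc identifies each group in row $t$ with $H_t(N\Gamma_{g,1};\Bbbk)$, and each face map with the identity. So $N\Gamma_{g,1}\to N\Gamma_{g,0}$ is a homology isomorphism in this range.

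If $g\geq6i+1$, then \eqref{eq:limit} is onto for $d=4i$. Hence the monomials of degree $4i$ are independent for $r\geq1$. They are pulled back from the closed surface, so they are independent for $r=0$ as well.

Now let $3\leq g\leq6i$. The fibrewise orientation cover of an $N_{g,0}$-bundle is an oriented surface bundle of genus $g-1$. Its rational Miller--Morita--Mumford classes are
\[
\kappa_{2j}=2\zeta_j,\qquad\kappa_{2j-1}=0,
\]
because its vertical Euler class squares to $p_1$ and the deck transformation reverses the orientation of the fibres; see \cite{ERW08}. Morita \cite{Mor03} proved that, in the rational cohomology of $\Gamma_{h,0}$, every $\kappa$-class is a polynomial in $\kappa_1,\dots,\kappa_{\lfloor h/3\rfloor}$. As $2i>\frac{g-1}3$, the class $\zeta_i$ is a polynomial in $\zeta_1,\dots,\zeta_{i-1}$. This relation pulls back to every $N\Gamma_{g,r}$, which completes the proof of Corollary \ref{cor:B}(2).

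In particular, in degree $4i$ the map \eqref{eq:limit} is rationally onto for $g=6i+1$ but not for $g=6i$. Hence $H_{4i}(N\Gamma_{6i,r};\Q)\to H_{4i}(N\Gamma_{6i+1,r};\Q)$ is not onto. This is the second assertion of Theorem \ref{thm:A}.
\end{proof}

\begin{remark}\label{rem:n}
Theorem \ref{thm:C} fails for $d=0$ and $n=2(g-1)$. The surjection $E(N_{g,1})^{\otimes n}\to\bigwedge^nE(N_{g,0})\cong\Bbbk$ is invariant. It vanishes on $E(N_{g-1,1})^{\otimes n}$, because $E(N_{g-1,1})$ has rank $n-1$.
\end{remark}

\begin{remark}
Adding a handle and then a crosscap is the same, up to conjugation, as adding three crosscaps. So the torus hole stabilization map $N\Gamma_{g-2,1}\to N\Gamma_{g,1}$ commutes with the maps \eqref{eq:limit}, and its relative homology with coefficients in $\Z[\frac12]$ vanishes for $3d\leq2g-5$. Together with Theorem \ref{thm:A}, this shows that the targets of the secondary stabilization maps of \cite{Vis21} are $2$-primary torsion throughout the range $3d<g$ considered there.
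\end{remark}

\appendix
\section{The complex of one-sided loops}

The connectivity that we need is due to Wahl \cite[\S3]{Wah08}. For the reader's convenience, we deduce it from her basic theorem by the usual argument with links.

In this appendix, chain complexes are augmented and a simplex with $p$ vertices has degree $p$. Joins then correspond to tensor products. We say that a complex \emph{starts in degree $j$} if its homology vanishes in lower degrees.

\begin{theorem}[Wahl]\label{thm:wahl}
The complex $\cA(N_{g,1})$ starts in degree $g-1$.
\end{theorem}

\begin{proof}
Let $X$ be a compact connected surface with $r$ boundary circles, and put $h=2-\chi(X)-r$. Let $\Delta\subset\partial X$ be a nonempty finite set that meets $r'$ of these circles. Give each point of $\Delta$ an orientation of the boundary, and assume that no orientation of $X$ induces all of them.

An arc with endpoints in $\Delta$ is \emph{one-sided} if its normal bundle has an orientation that agrees with the given ones at both ends. Let $\cF(X,\Delta)$ be the complex of systems of nontrivial, pairwise nonisotopic, one-sided arcs with disjoint interiors. By \cite[Theorem 2.3]{Wah08}, it is at least $(2h+r+r'-5)$-connected, so it starts in degree $h+r'-1$. For a disc this last claim is vacuous. Each piece obtained by cutting along a simplex inherits oriented points satisfying the same assumption.

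Let $\cB(X,\Delta)\subset\cF(X,\Delta)$ consist of the systems with connected complement. We claim that it also starts in degree $h+r'-1$. We induct on the maximal size of an arc system in $(X,\Delta)$.

Filter $\cF$ by the number of arcs in a simplex that have different complementary components on their two sides. The bottom term is $\cB$. The other quotients are sums, over the systems $\sigma$ of $p\geq1$ such arcs, of the join of the complexes $\cB(X_i,\Delta_i)$, shifted by $p$. Here $X_1,\dots,X_c$ are the pieces cut out by $\sigma$, and $c\geq2$. By induction and an Euler characteristic count, each summand starts in degree
\[
p+\sum_i(h_i+r_i'-1)=h+r'+c-2\geq h+r'.
\]
The claim follows.

Now take $X=N_{g,1}$ with $\Delta$ a single point, so that $\cB$ starts in degree $g$. The classes in $H^1(X;\F_2)$ dual to the arcs of a simplex of $\cB$ are independent. The complement of the simplex is orientable exactly when $w_1(X)$ lies in their span. So a simplex not in $\cA$ has a unique minimal face $\sigma$ with orientable complement.

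The quotient of the chains of $\cB$ by those of $\cA$ is therefore a sum, over such $\sigma$ with $p$ arcs, of the complex $\cB$ of the cut surface, shifted by $p$. The cut surface has $h+r'=g+1-p$. So the quotient starts in degree $g$, and $\cA$ starts in degree $g-1$.
\end{proof}

\end{document}
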